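\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\mq}{\mathcal{Q}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\gen}{span}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\girth}{girth}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{On the amenability of Fell bundles and their biduals}
\author{Claude}
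\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that amenability of Fell bundles over a discrete group, meaning
equality of the full and reduced $C^*$-algebras, is invariant under Morita
equivalence of biduals if and only if the group is exact. Every non-exact
group carries an amenable Fell bundle without Exel's approximation
property, and for some group there is a commutative example. For linear,
hyperbolic and mapping class groups, amenability is equivalent to the
approximation property, and so depends only on the centre of the bidual.
\end{abstract}
\maketitle

\par Abadie and Mart\'\i\ P\'erez showed in \cite{AM} that amenability
passes in both directions between a partial action and its Morita
enveloping action. Following them, we call a Fell bundle $\mb$
\emph{amenable} when the regular representation
$C^*(\mb)\to C^*_r(\mb)$ is injective; much of the later literature calls
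this the weak containment property. Their main theorem deals with a
sub-Fell bundle $\ma$ and a right ideal $\me\supseteq\ma$ of $\mb$ such
that $\ma\me\subseteq\me$, $\me\me^*\subseteq\ma$, and $\me^*\me$ spans a
dense subspace of each fibre. It says that $C^*(\ma)$ and $C^*(\mb)$ are
Morita equivalent, and that either both bundles are amenable or neither
is. This was extended to all equivalences of Fell bundles in
\cite{AF,ABF1}. Here we ask how much of the hypothesis the conclusion on
amenability needs when the group is discrete. We find that a Morita
equivalence of the biduals suffices precisely for exact groups. For linear,
hyperbolic and mapping class groups, an equivariant map between the centres
of the biduals is enough.

\par The question is tied to the \emph{weak containment problem}: does
amenability imply Exel's approximation property? For discrete groups this
is recorded as open in \cite{BF}. The answer is positive for actions of
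exact groups on commutative algebras \cite{Ma,BEW2}. By recent work of
Deng and Tian \cite{DT} and of Fu, Li and Zhang \cite{FLZ}, it is also
positive for the action of any countable group $G$ on $\ell^\infty(G)$.
The known counterexamples lie outside our setting. They are an action of
the connected group $PSL_2(\C)$ \cite{BEW2}, and the groupoids of Willett
\cite{Wi} and of Alekseev and Finn-Sell \cite{AFS}, which do not come from
partial actions \cite{BK}. We show that the answer is negative for every
non-exact discrete group, and that it can be negative for commutative
algebras. For the three classes of groups above we show that it is positive
for all Fell bundles. As far as we know, this is new even for free groups.

\par We now fix terminology and list some known facts. Unless stated
otherwise, $G$ is a discrete group, and tensor products of $C^*$-algebras
are minimal. A \emph{$G$-map} is an equivariant unital completely positive
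map, and $G$ acts on $\ell^\infty(G)$ by left translation. An action or
partial action is said to have a property when its Fell bundle has it. A
bundle $\mb=(B_t)_{t\in G}$ has the \emph{approximation property} if there
is a net of finitely supported maps $a_i:G\to B_e$ such that
$\sup_i\norm{\sum_sa_i(s)^*a_i(s)}<\infty$ and
$\sum_sa_i(ts)^*ba_i(s)\to b$ for all $t\in G$ and $b\in B_t$.

\par The finitely supported matrices $(k_{s,t})$ with
$k_{s,t}\in B_{st^{-1}}$ have a unique $C^*$-completion $\kk(\mb)$, on
which $G$ acts by $(r\cdot k)_{s,t}=k_{sr,tr}$. For the bundle of a partial
action this is a Morita enveloping action \cite{Ab}. For a global action on
$A$ it is a diagonal action on $A\otimes K(\ell^2G)$. We call
$\kk(\mb)^{**}$ the \emph{bidual} of $\mb$, and write $Z(\mb)$ for its
centre. Bundles $\ma$ and $\mb$ are \emph{$W^*$-equivalent} if $G$ acts on a
von Neumann algebra $L$ with invariant projections $p,q$ of central support
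$1$ such that $pLp\cong\kk(\ma)^{**}$ and $qLq\cong\kk(\mb)^{**}$
equivariantly. In that case $Z(\ma)\cong Z(\mb)$. We will use the following
facts.
\begin{enumerate}
\item[(F1)] $\mb$ is amenable, or has the approximation property, if and
only if the same holds for the action on $\kk(\mb)$. Equivalent bundles,
such as those in the theorem of \cite{AM}, give Morita equivalent actions,
and so are $W^*$-equivalent \cite{ABF1,ABF2}.
\item[(F2)] The approximation property implies amenability and passes to
quotient bundles \cite{Ex}.
\item[(F3)] An action of an exact group on $A$ has the approximation
property if and only if there is a $G$-map $\ell^\infty(G)\to Z(A^{**})$
\cite{AD,BEW1,BEW2,OS}.
\item[(F4)] Suppose a $C^*$-algebra is the closed span of a Fell bundle
$\mb$ of subspaces, and has a faithful conditional expectation onto $B_e$
that vanishes on the other fibres. Then it is $C^*_r(\mb)$ \cite{Ex}.
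\end{enumerate}

\section{Amenability and biduals}

\par Our main result is the following.

\begin{thm}\label{thm:main}
Let $G$ be a discrete group.
\begin{enumerate}
\item If $G$ is exact and $\ma$, $\mb$ are $W^*$-equivalent Fell bundles
over $G$, then $\ma$ is amenable if and only if $\mb$ is amenable.
\item If $G$ is not exact, then $G$ has an amenable action on a
$C^*$-algebra that is $W^*$-equivalent to a non-amenable action and does
not have the approximation property.
\item Suppose $G$ is linear over some field, or hyperbolic, or the mapping
class group of a surface of finite type. Then a Fell bundle over $G$ is
amenable if and only if it has the approximation property. Consequently,
if $\ma$ is amenable and there is a $G$-map $Z(\ma)\to Z(\mb)$, then $\mb$
is amenable.
\end{enumerate}
\end{thm}

\par We prove (1) and (2) in this section and (3) in the next. Part (1)
follows quickly from the criterion below, which is due to Buss, Echterhoff
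and Willett \cite{BEW1} and builds on \cite{Ma}. The new content of the
theorem is in (2) and (3).

\begin{lem}\label{lem:comm}
Let $G$ be exact and let $(\pi,u)$ be a nondegenerate covariant
representation of an action on $A$. Then $\pi\times u$ factors through
$A\rtimes_rG$ if and only if there is a $G$-map
$\ell^\infty(G)\to\pi(A)'$, where $G$ acts on $\pi(A)'$ by $\Ad u$.
\end{lem}
\begin{proof}
Put $A^+=A+\C1\subseteq M(A)$ and $D=\ell^\infty(G)\otimes A^+$. If
$\pi\times u$ factors through $A\rtimes_rG$, it extends to
$A^+\rtimes_rG\subseteq M(A\rtimes_rG)$. By Arveson's theorem it extends
further to a unital completely positive map on $D\rtimes_rG$. The
multiplicative domain of this map contains $A$ and $G$, so its restriction
to $\ell^\infty(G)$ is a $G$-map into $\pi(A)'$.

Conversely, the product of such a $G$-map with $\pi$ is a $G$-map on $D$.
By the covariant Stinespring theorem it integrates to a completely positive
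map on $D\rtimes G$ that agrees with $\pi\times u$ on $C_c(G,A)$. Since $G$
is exact, $D\rtimes G=D\rtimes_rG$ \cite[Chapters 4 and 5]{BO}, and this
algebra contains $A\rtimes_rG$.
\end{proof}

\par Call an action on a von Neumann algebra $M$ \emph{commutant amenable}
if every unital normal covariant representation $(\pi,u)$ admits a $G$-map
$\ell^\infty(G)\to\pi(M)'$. By the lemma, an action of an exact group on
$A$ is amenable if and only if $A^{**}$ is commutant amenable.

\par For (2) we use Kirchberg's theorem \cite{Ki} that
$B(\mh)\otimes C^*(F)=B(\mh)\otimes_{\max}C^*(F)$ when $F$ is free. Related
applications to crossed products, for groups whose full $C^*$-algebra has
the local lifting property, appear in \cite{BEW3,FLZ}. Let $F$ be the free
group on a finite set $S$, and let $U_p\in C^*(F)$ be the unitary given by a
word $p$ in $S^{\pm1}$. Given operators $(v_s)_{s\in S}$, we put
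$v_{s^{-1}}=v_s^*$, and $v_p=v_{s_1}\cdots v_{s_r}$ for
$p=s_1\cdots s_r$.

\begin{lem}\label{lem:kirch}
Let $(v_s)_{s\in S}$ be the partial isometries on $\ell^2(Y)$ given by
partial bijections of a set $Y$. Let $\pi:\ell^\infty(Y)\to B(\mh)$ be a
unital representation, and let $V_s\in B(\mh)$ satisfy
$V_s\pi(a)V_s^*=\pi(v_sav_s^*)$ for all $s\in S^{\pm1}$ and
$a\in\ell^\infty(Y)$. Then for all finite sums with
$a_p\in\ell^\infty(Y)$,
\[\Big\|\sum_p\pi(a_p)V_p\Big\|\le
\Big\|\sum_pa_pv_p\otimes U_p\Big\|_{B(\ell^2Y)\otimes C^*(F)}.\]
\end{lem}
\begin{proof}
Let $E:B(\ell^2Y)\to\ell^\infty(Y)$ be the diagonal expectation. Let
$\mathcal K$ be the Hilbert space obtained from $B(\ell^2Y)\odot\mh$ and
the form
$\pr{b\otimes\xi}{c\otimes\eta}=\pr{\pi(E(c^*b))\xi}{\eta}$. Then
$B(\ell^2Y)$ acts on $\mathcal K$ by left multiplication, and
$ba\otimes\xi=b\otimes\pi(a)\xi$ for $a\in\ell^\infty(Y)$.

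For $s\in S^{\pm1}$ put $W_s(b\otimes\xi)=bv_s^*\otimes V_s\xi$. We have
$E(cv_s^*)=v_sE(v_s^*c)v_s^*$ and $\pi(v_sav_s^*)V_s=V_s\pi(a)$. It follows
that $W_{s^{-1}}$ is formally adjoint to $W_s$. Moreover
$W_{s^{-1}}W_s(b\otimes\xi)=bv_s^*v_s\otimes\xi$, which defines a
projection. Thus $W_s$ is a partial isometry commuting with $B(\ell^2Y)$,
and
\[\widetilde W_s=\begin{pmatrix}W_s&1-W_sW_s^*\\
1-W_s^*W_s&-W_s^*\end{pmatrix}\]
is a unitary on $\mathcal K\oplus\mathcal K$ with inverse
$\widetilde W_{s^{-1}}$. By Kirchberg's theorem there is a representation
$\sigma$ of $B(\ell^2Y)\otimes C^*(F)$ with
$\sigma(b\otimes U_s)=b\widetilde W_s$. The isometry
$j\xi=(1\otimes\xi,0)$ satisfies $\sigma(a\otimes1)j=j\pi(a)$ and
\[\sigma(v_s\otimes U_s)j\xi
=\big(v_sv_s^*\otimes V_s\xi,\ v_s(1-v_s^*v_s)\otimes\xi\big)=jV_s\xi.\]
Hence $\sum\pi(a_p)V_p=j^*\sigma(\sum a_pv_p\otimes U_p)j$.
\end{proof}

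\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1) and (2)]
(1) By (F1) and Lemma~\ref{lem:comm} it suffices to show that $L$ is
commutant amenable if and only if $pLp$ is, when $p$ is an invariant
projection of central support $1$. A normal covariant representation
$(\pi,u)$ of $L$ compresses to one of $pLp$ on the range of $\pi(p)$. The
commutant of the latter is $\pi(L)'\pi(p)$, which is equivariantly
isomorphic to $\pi(L)'$. Every normal covariant representation of $pLp$, on
$\mh$ say, arises in this way from the induced representation on
$Lp\otimes_{pLp}\mh$. This proves (1).

(2) Exactness is preserved by directed unions, so $G$ has a non-exact
subgroup $H$ generated by a finite set $S$. Let $q:F\to H$ be the quotient
map and $\lambda$ the regular representation of $H$. The spaces
\[B_t=\overline{\gen}\{a\lambda_t\otimes U_p:\ a\in\ell^\infty(H),\
p\in F,\ q(p)=t\}\subseteq B(\ell^2H)\otimes C^*(F),\]
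with $B_t=0$ for $t\in G\setminus H$, form a Fell bundle $\mb$ over $G$.
The expectation $E\otimes\mathrm{id}$ is faithful, fixes $B_e$ and kills
the other fibres. By (F4) the spatial norm is the reduced norm. Apply
Lemma~\ref{lem:kirch} with $Y=H$ and $v_s=\lambda_s$. It shows that every
representation of $\mb$ is contractive for the spatial norm on the span of
the elements $a\lambda_{q(p)}\otimes U_p$, which is dense in $C^*(\mb)$.
Hence $\mb$ is amenable.

The trivial character of $F$ maps $B_t$ onto $\ell^\infty(H)\lambda_t$. So
the bundle $\mq$ of the action of $H$ on $\ell^\infty(H)/c_0(H)$, extended
by zero to $G$, is a quotient of $\mb$. Since $H$ is not exact, a theorem
of Roe and Willett \cite{RW} says that the last arrow in
\[C^*(\mq)\longrightarrow
(\ell^\infty(H)\rtimes_rH)/(c_0(H)\rtimes_rH)\longrightarrow C^*_r(\mq)\]
is not injective. The first arrow is onto, so $\mq$ is not amenable.

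Now let $B=\kk(\mb)$, and let $J$ be the kernel of the equivariant
surjection $B\to\kk(\mq)$. By (F1) the action on $B$ is amenable and the
action on $B/J$ is not. By (F2) the action on $B$ does not have the
approximation property. Finally, the action on $J\oplus B/J$ is not
amenable, although $(J\oplus B/J)^{**}\cong B^{**}$ equivariantly.
\end{proof}

\begin{rem}
Part (3) fails for non-exact groups by (2). It also fails for $PSL_2(\C)$,
which has an amenable action on the compact operators \cite{BEW2}. It is
natural to expect (3) to hold for all exact discrete groups, but we have
not been able to prove or disprove this. Our method does not settle even
the case of twisted group $C^*$-algebras when $G$ has no non-abelian free
subgroups.
\end{rem}

\section{Invariant forests}

\par To prove Theorem~\ref{thm:main}(3) we show that amenability forbids
forests with many edges over the centre of the bidual, and then that the
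absence of such forests gives the $G$-map of (F3).

\par Let a countable group $G$ act by measure preserving Borel
automorphisms on a standard $\sigma$-finite measure space $(X,\mu)$. Take a
Borel set $U$ with $0<\mu(U)<\infty$ and Borel sets
$Z_h\subseteq U\cap h^{-1}U$, $h\in G$, all but finitely many of them
empty. For $x\in X$ let $T_x$ be the bipartite graph on $I=G\times\{0,1\}$
in which
\[(g,0)\text{ is joined to }(gh^{-1},1)\iff g^{-1}x\in Z_h .\]
Left translation by $t\in G$ carries $T_x$ to $T_{tx}$. We call $(Z_h)$ a
\emph{large forest} if, for some $m$, every $T_x$ is acyclic with degrees
at most $m$, and $\sum_h\mu(Z_h)>2\sqrt m\,\mu(U)$.

\par Kernels built from paths in graphs of large girth are used in
\cite{DT,FLZ} to separate full and reduced norms. The next proof uses an
operator valued kernel of this kind.

\begin{prop}\label{prop:noforest}
Let $\alpha$ be a commutant amenable action of a countable exact group on a
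von Neumann algebra $M$ with separable predual. Suppose that
$Z(M)=L^\infty(X,\mu)$ with $\mu$ invariant, and that almost every factor
in the central decomposition of $M$ has type $\mathrm{III}_1$. Then $X$
carries no large forest.
\end{prop}
\begin{proof}
Let $(Z_h)$ be given, with every $T_x$ acyclic of degree at most $m$.
Normalize $\mu(U)=1$ and put $z_h=1_{Z_h}$. Represent $M$ in standard form
on $\mh$, with conjugation $J$ and canonical unitaries $V_g$ implementing
$\alpha_g$ \cite{Ha}. Let $\phi$ be a normal state whose restriction to the
centre is integration over $U$, and let $\xi$ be its vector in the natural
cone.

The functionals $\phi$ and $\phi\circ\alpha_h$ agree on the centre of
$Mz_h$. By the Connes--St\o rmer theorem \cite{CS}, any two normal states
of a $\mathrm{III}_1$ factor with separable predual are approximately
unitarily equivalent in norm. Applying it in each fibre, with a measurable
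selection, we find a unitary $a_h\in Mz_h$ such that
$\phi(a_h^*\,\cdot\,a_h)$ is as close as we like to
$\phi(\alpha_h(z_h\,\cdot\,))$. Put $w_h=Ja_hJ\in M'z_h$. These two
functionals are represented in the cone by $w_ha_h\xi$ and $z_hV_h^*\xi$,
both of squared norm $\mu(Z_h)$. Vectors in the cone satisfy
$\norm{\eta-\zeta}^2\le\norm{\omega_\eta-\omega_\zeta}$. So, given
$\epsilon>0$, we may arrange that
\begin{equation}\label{eq:mass}
\sum_h\pr{V_hw_ha_h\xi}{\xi}\ge\sum_h\mu(Z_h)-\epsilon .
\end{equation}

For $a=(g,0)$ and $b=(gh^{-1},1)$ put $l(b,a)=V_gw_hV_g^*$ and
$l(a,b)=l(b,a)^*$. Put $l=0$ on pairs from the same side. Then $l(b,a)$ is
a unitary of the summand of $M'$ that lies over
$\{x: a\text{ is joined to }b\text{ in }T_x\}$. Define
\[k(b,a)=\sum l(b_r,b_{r-1})\cdots l(b_1,b_0)\in M',\]
summing over all sequences of distinct vertices $a=b_0,\dots,b_r=b$, so that
$k(a,a)=1$. As the $T_x$ are acyclic, the terms have orthogonal central
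supports, and the sum converges strongly. Clearly
$k(tb,ta)=V_tk(b,a)V_t^*$.

The kernel $k$ is positive. Indeed, given a finite set $I_0\subseteq I$,
partition $X$ into countably many Borel sets according to the finite graph
formed by $I_0$ and the paths of $T_x$ between its points. Over one of
these sets choose a root in each component of that graph. There
$k(b,a)=k(b,o)k(a,o)^*$ if $a,b\in I_0$ lie in the component with root $o$,
and $k(b,a)=0$ if they lie in different components.

Form a Hilbert space from $\C[I]\odot\mh$ and the form
$\pr{\delta_a\otimes\eta}{\delta_b\otimes\zeta}=\pr{k(b,a)\eta}{\zeta}$.
The formulas
\[\pi(y)(\delta_a\otimes\eta)=\delta_a\otimes y\eta,\qquad
u_t(\delta_a\otimes\eta)=\delta_{ta}\otimes V_t\eta\]
define a normal covariant representation of $M$. Consider the unit vectors
$\xi_i=\delta_{(e,i)}\otimes\xi$, $i=0,1$. The vector $V_ha_h\xi$ is
supported over $hZ_h$, where $k((e,1),(h,0))=V_hw_hV_h^*$. Hence
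$\pr{u_h\pi(a_h)\xi_0}{\xi_1}=\pr{V_hw_ha_h\xi}{\xi}$. By \eqref{eq:mass}
and Lemma~\ref{lem:comm}, the element $y=\sum_h\lambda_ha_h$ of
$M\rtimes_rG$ has norm at least $\sum_h\mu(Z_h)-\epsilon$.

On the other hand, in the right regular representation on $\ell^2(G,\mh)$,
the matrix entry of $y$ from $g$ to $gh^{-1}$ is $\alpha_g(a_h)$. This is a
contraction supported over $gZ_h$. Disintegrating $\mh$ over $X$, we get
\[|\pr{y\eta}{\zeta}|\le\int_X\ \sum_{(g,0)\sim(g',1)\text{ in }T_x}
\norm{\eta(g)_x}\,\norm{\zeta(g')_x}\,d\mu(x)
\le2\sqrt m\,\norm\eta\,\norm\zeta ,\]
because the adjacency operator of a forest of degree at most $m$ has norm
at most $2\sqrt m$. Therefore $\sum_h\mu(Z_h)\le2\sqrt m$.
\end{proof}

\par To produce forests we need some control on cancellation in $G$. A
\emph{gauge} on $G$ is a pair of functions $N:G\to[1,\infty)$ and
$\kappa:G\to(0,1]$, both invariant under inversion, such that $N(e)=1$,
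$N(gh)\le N(g)N(h)$, $\kappa\ge N^{-2}$, and for some $C\ge1$
\begin{equation}\label{eq:gauge}
N(ab)N(bc)\le C\,N(b)\big(N(abc)+\kappa(b)N(a)N(b)N(c)\big)
\qquad(a,b,c\in G).
\end{equation}
Given finitely many gauges $(N_j,\kappa_j)$, put
$|g|=\max_j\log\kappa_j(g)^{-1}$. Let $H$ be a second countable locally
compact group with a right Haar measure. We call a homomorphism
$\rho:G\to H$ \emph{gauged} if there are finitely many gauges, a compact
neighbourhood $\Omega$ of the identity of $H$, and a constant $K$, such
that $\Omega\,\rho(\{g:|g|\le R\})$ has measure at most $Ke^{KR}$ for all
$R\ge0$.

\begin{lem}\label{lem:gauged}
The identity map of a hyperbolic group is gauged, and so is that of some
finite index subgroup of each mapping class group. Every homomorphism
$\rho:G\to GL_d(k)$, with $k$ a local field, is gauged.
\end{lem}
\begin{proof}
If $G$ acts isometrically on a Gromov hyperbolic space with base point $o$,
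then $N(g)=e^{d(o,go)}$ and $\kappa=N^{-2}$ form a gauge. Indeed,
\eqref{eq:gauge} follows from the four point condition for
$a^{-1}o,\,o,\,bo,\,bco$. A hyperbolic group acts on its Cayley graph. A
finite index subgroup of a mapping class group acts on finitely many
hyperbolic spaces in such a way that the orbit map into their product is a
quasi-isometric embedding \cite{BBF}. In both cases $\{g:|g|\le R\}$ grows
at most exponentially.

For $\rho:G\to GL_d(k)$ use Euclidean norms if $k$ is archimedean, and
supremum norms otherwise. Let $\sigma_1\ge\dots\ge\sigma_{2d}$ be the
singular values of $\rho'(g)=\rho(g)\oplus{}^t\rho(g)^{-1}$. They are the
same for $g$ and $g^{-1}$, and $\sigma_i\sigma_{2d+1-i}=1$. For
$1\le j\le d$ put
\[N_j=\sigma_1\cdots\sigma_j=\norm{\Lambda^j\rho'(g)},\qquad
\kappa_j=\sigma_{j+1}/\sigma_j .\]
Then $\norm{\Lambda^2\Lambda^j\rho'(g)}=\kappa_jN_j^2\ge1$. For matrices
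$a,b,c$ choose unit vectors $\xi,\xi'$ and unit functionals $f,f'$ with
$|f(ab\xi)|=\norm{ab}$ and $|f'(bc\xi')|=\norm{bc}$. The identity
\[f(ab\xi)f'(bc\xi')-f(abc\xi')f'(b\xi)
=(fa\wedge f')\big(\Lambda^2b\,(\xi\wedge c\xi')\big)\]
gives $\norm{ab}\norm{bc}\le\norm{abc}\norm b+\norm a\norm c
\norm{\Lambda^2b}$. So each $(N_j,\kappa_j)$ is a gauge. Finally
$\norm{\rho(g)^{\pm1}}\le\sigma_1\le\prod_j\kappa_j^{-1}\le e^{d|g|}$, and
the Haar measure of $\{y:\norm{y^{\pm1}}\le e^R\}$ grows at most
exponentially in $R$.
\end{proof}

\par The next proposition is a measured form of the Tits alternative. For
equivalence relations acting on hyperbolic spaces, a result of this kind
is due to Bowen \cite{Bo}. Our proof combines the entropy method of
\cite{KV} with a version of the avalanche principle of \cite{GS}.

\begin{prop}\label{prop:dich}
Let a countable group $G$ act on $(X,\mu)$ preserving $\mu$, and let
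$\rho:G\to H$ be gauged. If $X$ carries no large forest, then there is a
$G$-map $L^\infty(H)\to L^\infty(X)$, where $G$ acts on $H$ by left
translation through $\rho$.
\end{prop}
\begin{proof}
Fix a set $U$ of finite positive measure, and rescale so that $\mu(U)=1$. A
\emph{move} $\theta$ is a Borel map $c_\theta:U\to G$ with finite range such
that $x\mapsto\theta x:=c_\theta(x)x$ is a bijection of $U$. Moves preserve
$\mu$, and form a group under
$c_{\theta\theta'}(x)=c_\theta(\theta'x)c_{\theta'}(x)$.

For each $s\in G$ there are four moves such that, at every
$x\in U\cap s^{-1}U$, one of them has $c_\theta(x)=s$. To see this, split
$U\cap s^{-1}U$ into the set of fixed points of $s$ and three Borel sets
$D$ with $sD\cap D=\emptyset$. The first move equals $s$ on the fixed
points. Each of the others equals $s$ on $D$ and $s^{-1}$ on $sD$. All four
equal $e$ elsewhere.

Let $\Theta$ be a finite symmetric set of moves containing the identity,
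and let $w_n$ be a product of $n$ independent uniform elements of $\Theta$.
Let $\nu_x^n$ be the law of $\zeta\rho(c_{w_n}(x))$, where $\zeta$ is
uniform in $\Omega$ and independent of $w_n$. Then $\nu_x^{n+1}$ is the
average over $\theta\in\Theta$ of the right translates
$\nu^n_{\theta x}\,\rho(c_\theta(x))$. Let $\Ent$ denote entropy relative
to Haar measure, and put $\mathsf h_n=\int_U\Ent(\nu_x^n)\,d\mu$, which is
finite. The entropy of an average exceeds the average entropy by the mean
relative entropy. So Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\mathsf h_{n+1}-\mathsf h_n\ge\frac1{2|\Theta|}\sum_{\theta\in\Theta}
\int_U\norm{\nu^n_{\theta x}\,\rho(c_\theta(x))-\nu_x^{n+1}}_1^2\,d\mu(x).
\end{equation}

Suppose first that $\liminf(\mathsf h_{n+1}-\mathsf h_n)=0$ for all $U$ and
$\Theta$. Since $\Theta$ contains the identity, \eqref{eq:pinsker} yields,
for any $U$ and any finite $S\subseteq G$, a Borel field $(\nu_x)_{x\in U}$
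of absolutely continuous probability measures for which
\[\int_{U\cap s^{-1}U}\norm{\nu_{sx}\,\rho(s)-\nu_x}_1\,d\mu(x)
\qquad(s\in S)\]
is as small as we like. Let $\nu_x$ be the law of $\zeta$ for $x\notin U$,
and put $\Psi(f)(x)=\int f(y^{-1})\,d\nu_x(y)$. These maps are unital and
positive, and
$|\Psi(s\cdot f)(sx)-\Psi(f)(x)|\le\norm f\,\norm{\nu_{sx}\rho(s)-\nu_x}_1$.
As $U\uparrow X$, $S\uparrow G$ and the errors tend to $0$, any point-weak*
cluster point is a $G$-map.

Otherwise, for some $U$ and $\Theta$, the sequence $\mathsf h_n$ grows at
least linearly. We will construct a large forest. Below, probabilities and
means refer both to the random moves and to $x\in U$. As
$\kappa_j\ge N_j^{-2}$ and $N_j$ is submultiplicative,
$|c_{w_n}(x)|=O(n)$ uniformly. Condition on the integer
$\lceil|c_{w_n}(x)|\rceil$, which takes $O(n)$ values, and bound each
conditional entropy by the logarithm of the measure of the support. This
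gives
\[\mathsf h_n\le K\,\mathbb E|c_{w_n}(x)|+O(\log n).\]
Thus $\mathbb E|c_{w_n}(x)|$ grows linearly. Using the uniform bound again,
we find one of the gauges, say $(N,\kappa)$, and a $\delta>0$ such that for
infinitely many $n$
\begin{equation}\label{eq:long}
\mathbb P\big(\kappa(c_{w_n}(x))\le\epsilon^4\big)\ge\delta,
\qquad\text{where }\epsilon=e^{-\delta n}.
\end{equation}

The sequence $L_n=\mathbb E\log N(c_{w_n}(x))$ is subadditive, so
$2L_n-L_{2n}=o(n)$. Let $v,v'$ be independent copies of $w_n$. Then
$v'v^{-1}$ has the law of $w_{2n}$, and
$c_{v'}(x)c_v(x)^{-1}=c_{v'v^{-1}}(vx)$. Hence the nonnegative quantity
\[\Delta(v,v',x)=\log\frac{N(c_{v'}(x))\,N(c_v(x))}
{N(c_{v'}(x)c_v(x)^{-1})}\]
has mean $2L_n-L_{2n}$. It follows that
$\mathbb P(\Delta>\delta n)\to0$.

Fix $m>16/\delta^2$ and independent copies $v_1,\dots,v_m$ of $w_n$. Call
$x\in U$ \emph{bad} if $\Delta(v_i,v_j,x)$ or $\Delta(v_i^{-1},v_j^{-1},x)$
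exceeds $\delta n$ for some $i\ne j$. The expected measure of the set of
bad points tends to $0$. Put
\[D_i=\{x\in U:\ \kappa(c_{v_i}(x))\le\epsilon^4,\text{ and neither $x$ nor
$v_ix$ is bad}\}.\]
By \eqref{eq:long} we can choose $n$ and a realization of $v_1,\dots,v_m$
such that $2C\epsilon<1$ and $\sum_i\mu(D_i)\ge\delta m/2>2\sqrt m$. Let
$Z_h=\bigcup_i\{x\in D_i:c_{v_i}(x)=h\}$.

Regard $T_x$ as a multigraph, in which the edges coming from $D_i$ have
colour $i$. As $v_i$ is a bijection, each vertex meets at most one edge of
each colour. Consider a path of length $r\ge1$ whose consecutive edges have
different colours. Let $g_0,\dots,g_r$ be the $G$-coordinates of its
vertices, and put $b_k=g_k^{-1}g_{k-1}$ and $x_k=g_k^{-1}x$. For $0<k<r$
the elements $b_k^{-1}$ and $b_{k+1}$ are either $c_{v_i}(x_k)$ and
$c_{v_j}(x_k)$, or $c_{v_i^{-1}}(x_k)$ and $c_{v_j^{-1}}(x_k)$, with
$i\neq j$. Since $x_k$ is not bad,
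\[N(b_{k+1}b_k)\ge\epsilon N(b_{k+1})N(b_k).\]
Also $\kappa(b_k)\le\epsilon^4$, and so $N(b_k)\ge\epsilon^{-2}$, for all
$k$. Put $P_0=e$ and $P_k=b_k\cdots b_1$. We claim that
\begin{equation}\label{eq:aval}
N(P_k)\ge\frac{\epsilon}{2C}\,N(b_k)N(P_{k-1}).
\end{equation}
This is clear for $k=1$. If it holds for $k$, then \eqref{eq:gauge} applied
to $(b_{k+1},b_k,P_{k-1})$ gives
\begin{align*}
\epsilon N(b_{k+1})N(P_k)
&\le CN(P_{k+1})+C\epsilon^4N(b_{k+1})N(b_k)N(P_{k-1})\\
&\le CN(P_{k+1})+2C^2\epsilon^3N(b_{k+1})N(P_k).
\end{align*}
Since $2C^2\epsilon^3\le\epsilon/2$, the claim holds for $k+1$.

By \eqref{eq:aval}, $N(P_k)\ge(2C\epsilon)^{-1}N(P_{k-1})>N(P_{k-1})$.
Thus $g_r^{-1}g_0=P_r\ne e$, and the path is not closed. So no $T_x$ has
multiple edges or cycles. In particular the union defining $Z_h$ is
disjoint, whence $\sum_h\mu(Z_h)=\sum_i\mu(D_i)>2\sqrt m$. This is a large
forest, contrary to the hypothesis.
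\end{proof}

\par For linear groups we must combine the maps given by many local fields.
The choice of valuations below follows the method of Guentner, Higson and
Weinberger \cite{GHW}.

\begin{lem}\label{lem:linear}
Let a finitely generated linear group $G$ act on $Z=L^\infty(X)$. Suppose
that for every local field $k$ and every homomorphism
$\rho:G\to H=GL_d(k)$ there is a $G$-map $L^\infty(H)\to Z$. Then there is
a $G$-map $\ell^\infty(G)\to Z$.
\end{lem}
\begin{proof}
A function $\varphi:G\to Z$ is of positive type if all finite matrices
$(s\cdot\varphi(s^{-1}t))_{s,t}$ are positive. Products and pointwise weak*
limits of such functions are of positive type. Call $\ell:G\to[0,\infty)$
\emph{good} if, for every finite $S\subseteq G$ and $\epsilon>0$, there is
a $\varphi$ of positive type such that $\varphi(e)=1$,
$\norm{1-\varphi(s)}\le\epsilon$ on $S$, and $\ell$ is bounded on the
support of $\varphi$. Finite sums of good functions are good. By
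\cite[Th\'eor\`eme 3.3]{AD} it suffices to find, for all $S$ and
$\epsilon$, such a $\varphi$ with finite support.

For $y\in H$ let $\ell(y)=\log\max(\norm y,\norm{y^{-1}})$. Put
$\ell_\rho=\ell\circ\rho$ and $r=\max(1,\max_S\ell_\rho)$. We first show
that $\varphi$ can be taken with support in $\{\ell_\rho\le Cr\}$, where
$C$ depends only on $d$, $k$ and $\epsilon$.

Write the elements of the upper triangular group $B\subseteq H$ as $na$,
with $n$ unipotent and $a$ diagonal. Then $m=dn\,da$ is a right Haar
measure. For $L>0$ let
\[\Phi=\{na:\ \big|\log|a_i|\big|\le Lr,\ \
\log|n_{ij}|\le L^2r(j-i)\text{ for }i<j\}.\]
Let $na\in\Phi$, and let $b=n'a'\in B$ satisfy $\ell(b)\le r$. Then
$nab=n(an'a^{-1})\,aa'$, and the entries of $an'a^{-1}$ are at most
$e^{(2L+2)r}$. So right multiplication by $b$ changes $\log|a_i|$ by at
most $r$, and changes $n_{ij}$ by at most
$d\,e^{-(L^2-2L-2)r}e^{L^2r(j-i)}$. Hence, for $L$ large in terms of $d$,
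$k$ and $\epsilon$ only, the positive definite function
$\psi(b)=m(\Phi b\cap\Phi)/m(\Phi)$ is at least $1-\epsilon$ where
$\ell(b)\le r$. It is supported in $\Phi^{-1}\Phi$, where $\ell\le Cr$.

Choose a Borel Iwasawa decomposition $y=\sigma(y)b(y)$, with $\sigma(y)$ an
isometry and $b(y)\in B$, and put
\[\varphi_0(g)(y)=\psi\big(b(y)\,b(\rho(g)^{-1}y)^{-1}\big).\]
Then $\varphi_0:G\to L^\infty(H)$ is of positive type. The argument of
$\psi$ equals $\sigma(y)^{-1}\rho(g)\sigma(\rho(g)^{-1}y)$, on which $\ell$
takes the value $\ell_\rho(g)$. Composing $\varphi_0$ with the given
$G$-map yields $\varphi$.

Thus each $\ell_\rho$ is good. As $C$ is uniform, weak* cluster points show
more: if $\rho_n:G\to GL_d(k)$ and $T_n\to\infty$, with $d$ and $k$ fixed,
then any finite pointwise limit of $\ell_{\rho_n}/T_n$ is good.

The entries of $G$ lie in a finite extension of $k_0(t_1,\dots,t_l)$, where
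$k_0$ is a prime field. Increasing $d$, we may assume that they lie in
$R[1/f]$, where $R$ is $\Z[t]$ or $\mathbb F_p[t]$ and $0\ne f\in R$. Let
$v$ be either $-\deg$, or the order of vanishing along an irreducible
factor $P$ of $f$ in $k_0[t]$. Let $\ell_v(g)$ be the maximum of $-v$ over
the entries of $g$ and $g^{-1}$. We claim that $\ell_v$ is good.

Every finitely generated field embeds in a local field, and local fields
have infinite transcendence degree. So for $P$ we can choose a local field
$k$, a generic point $\tau\in k^l$ of $\{P=0\}$, and $\tau'\in k^l$ such
that $\tau+\tau'$ has algebraically independent coordinates. For
$0\ne Q\in k_0[t]$, the polynomial $u\mapsto Q(\tau+u\tau')$ is nonzero. It
vanishes at $0$ to order $c\,v(Q)$, where $c\geq1$ is the order for $P$.
For small $u\ne0$, evaluation at $\tau+u\tau'$ defines
$\rho_u:G\to GL_d(k)$, and $\ell_{\rho_u}/\log|u|^{-1}\to c\,\ell_v$ as
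$u\to0$. For $v=-\deg$ evaluate instead at $\tau'/u$, where $\tau'$ has
algebraically independent coordinates. This proves the claim.

So there is a $\varphi_1$, within $\epsilon/2$ of $1$ on $S$, on whose
support $\sum_v\ell_v$ is bounded. The entries of the matrices in this
support lie in a finite dimensional $k_0$-subspace $V$ of $k_0[t,1/f]$. In
positive characteristic $V$ is finite, and we are done.

In characteristic zero choose finitely many $\tau\in\Z^l$, with
$f(\tau)\ne0$, whose evaluations separate the points of $V$. Each gives a
homomorphism $G\to GL_d(\Z[1/f(\tau)])$. View it in $GL_d(\R)$ and in
$GL_d(\Q_p)$ for all $p\mid f(\tau)$. The sum of all the resulting
functions $\ell_\rho$ is good, and gives a $\varphi_2$ within $\epsilon/2$
of $1$ on $S$. On the support of $\varphi_2$ each of our evaluations takes
finitely many values. Hence $\varphi_1\varphi_2$ has finite support.
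\end{proof}

\begin{lem}\label{lem:sep}
Let $\mb$ be an amenable Fell bundle over a countable group. Let
$\mathcal F$ be an upward directed family of separable sub-Fell bundles
that covers $\mb$ and contains the closure of the union of each of its
increasing sequences. Then every member of $\mathcal F$ lies in an amenable
member.
\end{lem}
\begin{proof}
The limit along $\mathcal F$ of the decreasing net $\norm f_{C^*(\ma)}$ is
a $C^*$-seminorm on $C_c(\mb)$. So it is at most
$\norm f_{C^*(\mb)}=\norm f_r$. The limit is attained, because countable
subsets of $\mathcal F$ have upper bounds. Given $\ma_n\in\mathcal F$,
choose $\ma_{n+1}\supseteq\ma_n$ at which it is attained for all $f$ in a
countable $\ell^1$-dense subset of $C_c(\ma_n)$. Sub-bundles inherit the
reduced norm, so the closure of $\bigcup_n\ma_n$ is amenable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
The groups in question are exact \cite{GHW,BO,Ham}. By (F1)--(F3), both
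assertions will follow if, for every amenable action of $G$ on a
$C^*$-algebra $A$, we find a $G$-map $\ell^\infty(G)\to Z(A^{**})$.

Amenability passes to a subgroup $G_0$, since its full and reduced crossed
products embed in those of $G$. A $G_0$-map on $\ell^\infty(G_0)$ gives one
on $\ell^\infty(G)$ by restriction of functions. We can average such maps
over finitely many cosets, and take cluster points along a directed union
of subgroups. By Lemma~\ref{lem:gauged} we may therefore assume that $G$ is
finitely generated, and either is linear or has gauged identity map.

By Lemma~\ref{lem:sep}, $A$ is a directed union of separable invariant
subalgebras $A_i$ on which the action is amenable. A cluster point of
$G$-maps $\ell^\infty(G)\to Z(A_i^{**})\subseteq A^{**}$ is unital and has
range in $Z(A^{**})$. So we may assume that $A$ is separable. Then $A^{**}$
is a product of invariant summands $M_0$ with separable predual. Each of
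them is commutant amenable, and it suffices to find a $G$-map into
$Z(M_0)=L^\infty(X_0,\mu_0)$.

Let $X=X_0\times\R$ carry the Maharam extension
$g(x,t)=(gx,t+\log r_g(x))$, where $r_g=d(\mu_0\circ g)/d\mu_0$. It
preserves $\mu=\mu_0\times e^{-t}dt$. Let $R_\infty$ be the hyperfinite
$\mathrm{III}_1$ factor, and put
\[M=M_0\mathbin{\bar\otimes}L^\infty(\R)\mathbin{\bar\otimes}R_\infty .\]
Give $M$ the action $\alpha$ that extends the actions on $M_0$ and on
$Z(M)=L^\infty(X)$ and fixes $R_\infty$. The factors in the central
decomposition of $M$ have type $\mathrm{III}_1$.

We check that $M$ is commutant amenable. Let $\Lambda$ be the product of
the group of characters of $\R$ with a locally finite group of unitaries
generating $R_\infty$. It is amenable as a discrete group, commutes with
$M_0$, and together with $M_0$ generates $M$. Moreover
$\alpha_g(w)w^*\in Z(M_0)$ for $w\in\Lambda$. Let $(\pi,u)$ be a normal
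covariant representation of $M$. Then $\Ad\pi(\alpha_g(w))$ and $\Ad\pi(w)$
agree on $\pi(M_0)'$. So averaging $\Ad\pi(w)$ against an invariant mean on
$\Lambda$ gives a $G$-map $\pi(M_0)'\to\pi(M)'$. Composing it with a
$G$-map $\ell^\infty(G)\to\pi(M_0)'$ proves the assertion.

By Proposition~\ref{prop:noforest}, $X$ carries no large forest.
Proposition~\ref{prop:dich}, with Lemmas~\ref{lem:gauged} and
\ref{lem:linear} in the linear case, now gives a $G$-map
$\ell^\infty(G)\to L^\infty(X)$. The translations of $\R$ commute with $G$.
Averaging over them with an invariant mean gives a $G$-map
$L^\infty(X)\to L^\infty(X_0)$, and this completes the proof.
\end{proof}

\section{Consequences for partial actions}

\par We end with two results on partial actions. The first shows that
exactness cannot be removed from the theorem of \cite{BEW2} on commutative
algebras. The use of finite quotients to recover a full norm comes from
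\cite{Wi,AFS}, and the use of coverings in small cancellation presentations
comes from \cite{AO}.

\begin{thm}\label{thm:comm}
There is a partial action of a finitely generated group $\Gamma$ on a
compact metrizable space, with clopen domains, that is amenable and does
not have the approximation property. Its enveloping action is an action on
a second countable locally compact Hausdorff space $Y$ that is not
topologically amenable, although
$C_0(Y)\rtimes\Gamma=C_0(Y)\rtimes_r\Gamma$.
\end{thm}
\begin{proof}
By a theorem of Osajda \cite{Os} there are finite connected $d$-regular
graphs $\Theta_n$, with $d\ge3$ and girth tending to infinity, whose edges
can be oriented and labelled by a finite set $S$ with two properties. No
two edges with the same label share their origin or their terminus. And the
word read along a non-backtracking path of length at least
$\girth(\Theta_n)/6$ in $\Theta_n$ is read along no other path in
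$\bigsqcup_m\Theta_m$. Let $X$ be the vertex set of this union. Define
$v_s$ on $\ell^2(X)$ by $v_s\delta_y=\delta_x$ if there is an edge labelled
$s$ from $x$ to $y$, and $v_s\delta_y=0$ if there is no such $x$.

The regular representations of the finite quotients of $F$ form a directed
family that separates the points of $C^*(F)$ \cite{LS}. By Dini's theorem
there are finite quotients $Q_n$ such that
\begin{equation}\label{eq:fd}
\norm{(\mathrm{id}\otimes\lambda_{Q_n})(y)}\ge(1-2^{-n})\norm y
\quad\text{for all }y\in B(\ell^2\Theta_n)\otimes\gen\{U_p:|p|\le n\}.
\end{equation}
Let $\Theta_n\times Q_n$ be the labelled covering of $\Theta_n$ whose
partial isometries are $v_s\otimes\lambda_{Q_n}(s)$. The right action of
$Q_n$ shows that its components are mutually isomorphic regular coverings.
Let $\hat\Theta_n$ be one of them. Let $\hat X$ be the vertex set of
$\bigsqcup_n\hat\Theta_n$, and let $\hat v_s$ be the corresponding
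operators on $\ell^2(\hat X)$.

Two non-backtracking paths with the same label, one of which lies in
$\hat\Theta_n$ and has length at least $\girth(\Theta_n)/6$, have the same
projection. So they differ by a deck transformation. Thus
$\bigsqcup_n\hat\Theta_n$ satisfies the graphical small cancellation
condition $Gr'(1/6)$. Let $\Gamma$ be generated by $S$, with the labels of
the closed paths of this graph as relators. By \cite[Lemma 2.15]{GrS} there
are label preserving isometric embeddings $\iota$ of the graphs
$\hat\Theta_n$ in the Cayley graph of $\Gamma$.

For $g\in\Gamma$ put $t_g\delta_y=\delta_x$ if $x$ and $y$ lie in the same
$\hat\Theta_n$ and $\iota(x)g=\iota(y)$, and $t_g\delta_y=0$ if there is no
such $x$. This defines a partial action on $\hat X$. Regard
$\ell^\infty(X)$ as a subalgebra of $\ell^\infty(\hat X)$, and put
\[A=c_0(\hat X)+\ell^\infty(X).\]
Since $\iota$ is isometric, the partial bijection $t_g$ is the union of the
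finitely many $\hat v_p$ with $p$ a shortest word representing $g$. The
domains of the $\hat v_p$ are pulled back from $X$. So
$t_g=\sum_p\hat v_pe_p$ for some orthogonal projections
$e_p\in\ell^\infty(X)$. It follows that $t_gAt_g^*\subseteq A$. Hence
$\Gamma$ acts partially on $A$, with unital ideals $At_gt_g^*$ and Fell
bundle $\mb=(At_g)_g$. By (F4), the reduced norm is the operator norm on
$\ell^2(\hat X)$.

We show that $\mb$ is amenable. The elements $f=f_0+\sum_pa_p\hat v_p$,
with $f_0$ a finitely supported block diagonal matrix and
$a_p\in\ell^\infty(X)$, are dense in $C^*(\mb)$. The characteristic
function $z_n$ of $\hat\Theta_n$ is a central projection, and
$z_nC_c(\mb)$ is the matrix algebra $B(\ell^2\hat\Theta_n)$. So
$\norm{z_nf}_{C^*(\mb)}\le\norm f_r$. Take $j$ so large that
$z=1-\sum_{n<j}z_n$ kills $f_0$ and all the words $p$ have length at most
$j$. Lemma~\ref{lem:kirch}, applied to $\ell^\infty(X)$ and the $v_s$,
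together with \eqref{eq:fd}, gives
\[\norm{zf}_{C^*(\mb)}\le\sup_{n\ge j}
\Big\|\sum_p(a_pv_p)|_{\ell^2\Theta_n}\otimes U_p\Big\|
\le(1-2^{-j})^{-1}\norm f_r .\]
Letting $j\to\infty$, we get $\norm f_{C^*(\mb)}\le\norm f_r$.

By Lemma~\ref{lem:sep} there is a separable unital invariant subalgebra
$A_0\subseteq A$, containing $c_0(\hat X)$ and all the projections
$t_gt_g^*$ and $\hat v_s\hat v_s^*$, such that $\mb_0=(A_0t_g)_g$ is
amenable. Its spectrum is the compact space of the statement.

Let $\mq$ be the quotient of $\mb_0$ by $(c_0(\hat X)t_g)_g$, and let
$T=\sum_{s\in S}(\hat v_s+\hat v_s^*)$ be the adjacency operator. The
states given by the constant unit vectors on the $\hat\Theta_n$ cluster at
a state of $C^*(\mq)$ that takes the value $d$ at $T$. On the other hand,
the girths tend to infinity. So the canonical expectation of $C^*_r(\mq)$
sends $T^{2k}$ to the number of closed walks of length $2k$ at a vertex of
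the $d$-regular tree, which is at most $(2\sqrt{d-1})^{2k}$. This
expectation is faithful, so $\norm T_{C^*_r(\mq)}\le2\sqrt{d-1}<d$. Thus
$\mq$ is not amenable, and by (F2) $\mb_0$ does not have the approximation
property.

As the domains are clopen, the partial action has an enveloping action on a
second countable locally compact Hausdorff space $Y$ \cite{Ab}. It is
amenable by \cite{AM}. By \cite{ABF2} it does not have the approximation
property, so it is not topologically amenable.
\end{proof}

\par We do not know whether $Y$ can be taken compact. Our second result
includes, for the groups of Theorem~\ref{thm:main}(3), an extension of the
Zeller-Meier type theorem in \cite[Theorem 3.2]{AM}. It needs neither a
unital enveloping action nor an invariant state on the whole algebra.

\begin{cor}
Let $G$ be a linear, hyperbolic or mapping class group, and let $\alpha$ be
a partial action of $G$ on a nonzero $C^*$-algebra $A$, with Fell bundle
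$\mb_\alpha$.
\begin{enumerate}
\item $G$ is amenable if and only if $\alpha$ is amenable and
$Z(\mb_\alpha)$ has an invariant state.
\item If $A$ is nuclear, then $\alpha$ is amenable if and only if
$A\rtimes_{\alpha,r}G$ is nuclear.
\end{enumerate}
\end{cor}
\begin{proof}
If $\alpha$ is amenable, Theorem~\ref{thm:main}(3), (F1) and (F3) give a
$G$-map $\ell^\infty(G)\to Z(\mb_\alpha)$. Composing it with an invariant
state gives an invariant mean on $G$. The converse in (1) is standard. For
(2), a bundle with the approximation property and nuclear unit fibre has a
nuclear reduced algebra, and a bundle with nuclear reduced algebra is
amenable \cite{Ex}.
\end{proof}

\end{document}
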